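# Thresholds for arbitrary factors in random graphs and percolated hypergraph systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Han, Hu, Wei and Yang determined the threshold for a transversal $F$-factor in a randomly sparsified Dirac system when $F$ is strictly 1-balanced. We determine it, up to a constant factor, for every graph $F$, under the same minimum degree condition. The case of a single complete host is already new: we prove the conjecture of Johansson, Kahn and Vu on the threshold for $F$-factors in $G(n,p)$, and its analogue for every uniform hypergraph. For hypergraph systems we improve the general bound of Han, Hu, Wei and Yang and answer their question on a common sparsification.

## 1. Introduction

Let $F$ be a $k$-graph, $k\ge2$, with $s$ vertices and $t\ge1$ edges. Write $e(U)$ for the number of edges inside $U\subseteq V(F)$, and put
$$m=m_1(F)=\max_{|U|\ge2}\frac{e(U)}{|U|-1}.$$
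A nonempty set $U$ is *tight* if $e(U)=m(|U|-1)$. In particular, singletons are tight.

For a vertex $v$, let $\sigma_v$ be the least value of $e(U)$ over tight sets $U\ni v$ with $|U|\ge2$. For an edge $e$, let $\sigma_e$ be the least value of $e(U)$ over tight sets $U\supseteq e$. We use the conventions $\min\emptyset=\infty$ and $1/\infty=0$. Set
$$\sigma=\max_v\sigma_v,\qquad \sigma^*=\min\{\sigma,\max_e\sigma_e\},\qquad \sigma_-=\min_v\sigma_v .$$
Then $\sigma_-\le\sigma^*\le\sigma$, and $\sigma^*=\sigma$ if $F$ has no isolated vertices. The hypergraph $F$ is *strictly 1-balanced* if $V(F)$ is the only tight set of size at least two. In that case all three parameters equal $t$.

All hosts below are $k$-graphs on the same $sn$ vertices. A *transversal $F$-factor* of $(H_1,\dots,H_{tn})$ is an $F$-factor whose edges are labelled bijectively by the *colours* $1,\dots,tn$, so that the edge of colour $i$ lies in $H_i$.

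The *relative degree* of a host is its minimum $d$-degree divided by $\binom{sn-d}{k-d}$. As in [6], $\delta_{F,d}$ is the infimum of the relative degrees that force an $F$-factor for all large $n$. The threshold $\delta^T_{F,d}$ is defined in the same way for transversal $F$-factors. We consider three models, each with a degree threshold $\delta_0$ and a probability $p_0$.

| Model | Factor sought | $\delta_0$ | $p_0$ |
|---|---|---|---|
| **U** (uncoloured) | $F$-factor in $H\cap G$ | $\delta_{F,d}$ | $n^{-1/m}(\log n)^{1/\sigma}$ |
| **C** (common) | transversal $F$-factor in $(H_i\cap G)_i$ | $\delta^T_{F,d}$ | $n^{-1/m}(\log n)^{1/\sigma}$ |
| **I** (independent) | transversal $F$-factor in $(H_i\cap G_i)_i$ | $\delta^T_{F,d}$ | $n^{-1-1/m}(\log n)^{1/\sigma^*}$ |

Here $G,G_1,G_2,\dots$ are independent copies of the binomial random $k$-graph $G^{(k)}(sn,p)$.

### Previous results

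Johansson, Kahn and Vu [9, Conjecture 1.1 and Lemma 1.4] conjectured that the threshold for an $F$-factor in $G(n,p)$ is $n^{-1/m}(\log n)^{1/\sigma}$ for every graph $F$. They proved this for strictly 1-balanced graphs and hypergraphs, for which the sharp threshold is now known [15, 2]. Gerke and McDowell [4] proved the conjecture for graphs with $\sigma=\infty$, extending [1, 16]. For arbitrary $F$, the theorem of Frankston, Kahn, Narayanan and Park [3] gives the upper bound $O(n^{-1/m}\log n)$.

For hosts of relative degree at least $\delta_0+\alpha$, the following was known.

- In model U, Kelly, Müyesser and Pokrovskiy [12] and Joos, Lang and Sanhueza-Matamala [10] proved that $p\ge Cp_0$ suffices for strictly 1-balanced $F$.
- In model I, Han, Hu, Wei and Yang [6, Theorem 1.6] proved the same statement. For general $F$ they obtained the bound $Cn^{-1-1/m}\log n$ [6, Theorem 1.7].
- In model C, they asked whether $p\ge Cp_0$ suffices for strictly 1-balanced $F$ [6, Question 1], and reported a positive answer for complete graphs.

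### New results

**Theorem 1.** *For every $k$-graph $F$ with at least one edge there are $c,C>0$ such that, with high probability (whp), $G^{(k)}(sn,p)$ has an $F$-factor if $p\ge Cn^{-1/m}(\log n)^{1/\sigma}$, and has none if $p\le cn^{-1/m}(\log n)^{1/\sigma}$.*

**Theorem 2.** *Let $F$ be any $k$-graph with at least one edge, let $1\le d<k$, and let $\alpha>0$. There are $c,C>0$ such that the following holds in each of the models U, C and I, whenever all hosts have relative degree at least $\delta_0+\alpha$.*

*(a) If $p\le cp_0$, then whp the factor does not exist. This holds for arbitrary hosts.*

*(b) If $k=2$ and $p\ge Cp_0$, then whp the factor exists.*

*(c) For every $k$, whp the factor exists if $p\ge Cp_0^-$, where $p_0^-$ is $p_0$ with the exponent of $\log n$ replaced by $1/\sigma_-$.*

*(d) For every $k$, whp the factor exists if $p\ge Cp_0$ and the relative degrees are also at least $1-1/t+\alpha$.*

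Parts (a) and (b) determine the order of the threshold for all graphs in all three models. For example, let $F$ be $K_4$ together with a fifth vertex of degree two. The threshold in model I is $n^{-3/2}(\log n)^{1/8}$, whereas [6] gives $O(n^{-3/2}\log n)$.

Part (c) contains Theorems 1.6 and 1.7 of [6] and answers Question 1 of [6] positively. It is optimal whenever $\sigma_-=\sigma$. When $k\ge3$ and $\sigma_-<\sigma$, we do not determine the optimal exponent at the Dirac threshold for every $F$. However, the restriction to graphs in (b) is necessary.

**Proposition 3.** *There is a 3-graph $F$ with $m=1$, $\sigma_-=4$, $\sigma=\infty$ and $\delta_{F,1}\le1/4$, and there are hosts of relative degree $0.32-o(1)$ (for $d=1$), such that in model U whp there is no $F$-factor for $p\le cn^{-1}(\log n)^{1/4}$.*

### Method

For general $F$, the copies of $F$ in a random graph cluster around copies of its tight subgraphs, so they cannot be treated as independent. We mark a vertex $v$ and first expose the maximal tight subgraphs of $F-v$ (Section 3). Conditionally on these, the copies of $F$ dominate an independent family in which each vertex lies in order $\log n$ copies (Section 4). We then construct a spread distribution on factors that use only the exposed subgraphs (Section 5) and apply [3].

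The coupling extends Riordan's thinning argument [15], which was combined with [3] in [12]. The index vectors in Section 5 come from the lattice method of Keevash and Mycroft [11] and Han [5]. The sampling hypothesis (T) below is in the spirit of Lang [13].

## 2. A general theorem

Let $P$ be a uniform hypergraph on $[r]$, of uniformity at least two and with at least one edge. Its vertices are called *roles*. In Sections 2–6, tightness, $m$ and $\sigma_v$ refer to $P$.

Partition $[r]$ into *sorts* $R_i$. Let $V$ be a disjoint union of sets $V^i$ with $|V^i|=|R_i|n$, and put $N=|V|=rn$. A subset of $V$ is *balanced* if, for some integer $\ell\ge0$, it has $\ell|R_i|$ elements in each $V^i$.

Let $\mathcal K=\mathcal K_n$ be a family of injections $\phi:[r]\to V$ with $\phi(R_i)\subseteq V^i$ for all $i$. Its members are called *copies*. A *tiling* of a set is a collection of copies whose images partition that set.

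Fix $\rho\in\mathbb N\cup\{\infty\}$, and call a role $v$ *good* if $\sigma_v\ge\rho$. For constants $\beta,\gamma>0$ and a function $L:(0,1)\to\mathbb N$, consider the following conditions.

**(R)** For every $x\in V$ there is a good role $v$ such that at least $\beta N^{r-1}$ copies send $v$ to $x$.

**(T)** For every $\eta\in(0,1)$ and all large $n$, the following holds. Let $S\subseteq Z$ be balanced sets with $|Z|\le\gamma N$ and $|S|\in\{0,r\}$. If $U$ is a uniformly random balanced subset of $V\setminus Z$ of size $rL(\eta)$, then $U\cup S$ has a tiling with probability at least $1-\eta$.

**Theorem 4.** *Assume (R) and (T). There is $C=C(P,\beta,\gamma,L)$ with the following property. Let $G$ be the binomial random hypergraph on $V$ with the uniformity of $P$ and edge probability at least $CN^{-1/m}(\log N)^{1/\rho}$. Then whp $V$ has a tiling by copies that map every edge of $P$ into $G$.*

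We use the standard inequalities of Chernoff, McDiarmid, Harris, Janson and van den Berg–Kesten, and the following three lemmas.

**Lemma 5** (Frankston, Kahn, Narayanan and Park [3]). *There is an absolute constant $K_0$ with the following property. Let $\mathcal A$ be a random $n$-subset of a finite set $X$, and let $q_z>0$ satisfy $\mathbb P(S\subseteq\mathcal A)\le\prod_{z\in S}q_z$ for all $S\subseteq X$. Keep each $z$ independently with probability $\min\{1,K_0q_z\log n\}$. Then whp, as $n\to\infty$, the kept set contains a possible value of $\mathcal A$.*

The usual statement has all $q_z$ equal. To reduce to it, put $q=\min q_z$, replace each $z$ by $\lceil q_z/q\rceil$ clones, and let $\mathcal A$ choose its clones independently and uniformly.

**Lemma 6** (see [17, Corollary 6.20]). *For every $c>0$ there is $c'>0$ with the following property. Every bipartite graph on $(X,Y)$ with at least $c|X||Y|$ edges has sets $X'\subseteq X$ and $Y'\subseteq Y$, each of relative size at least $c'$, such that every pair in $X'\times Y'$ is joined by at least $c'|X||Y|$ walks of length three.*

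The third lemma is a weak form of regularity. A *box* is a product of $r$ sets. Given a partition, a *cell* is a box whose sides are parts.

**Lemma 7.** *For every $\zeta>0$ there is $q_0$ with the following property. For every $\mathcal D\subseteq X^r$ there is a partition of $X$ into at most $q_0$ parts such that all but $(r+3)\zeta|X|^r$ members of $\mathcal D$ lie in dense cells. Here a cell is dense if its sides have size at least $\zeta|X|/q_0$, and $\mathcal D$ has density at least $\zeta$ in every sub-box whose sides have relative size at least $\zeta$.*

*Proof.* Start with the trivial partition. Call a cell irregular if $\mathcal D$ has density at least $2\zeta$ in it but some sub-box violates the last condition. If the irregular cells have total size more than $\zeta|X|^r$, refine the partition by the sides of one such sub-box in each of them. The mean square density increases by at least $\zeta^{r+3}$. The process therefore stops with a bounded number of parts; let $q_0$ be this bound.

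Irregular cells, cells of density below $2\zeta$, and cells with a small side contain at most $\zeta|X|^r$, $2\zeta|X|^r$ and $r\zeta|X|^r$ members respectively. ∎

## 3. Exposing the blocks

In Sections 3–5 put
$$\lambda=C(\log N)^{1/\rho},\qquad p=\lambda N^{-1/m},$$
where the large constant $C$ is chosen last.

A *labelled edge* is a pair $(e,\psi)$ with $e\in E(P)$ and $\psi:e\to V$ any map. The labelled edges of a map $\phi$ are the pairs $(e,\phi|_e)$ with $e$ inside its domain. A *sample* contains each labelled edge independently with probability $p$.

Take the union of boundedly many independent samples, discard the non-injective $\psi$, and forget the labels. The result is a binomial random hypergraph with edge probability $O(p)$. So it suffices to find a tiling of $V$ whose labelled edges lie in such a union.

For nonempty $U\subseteq[r]$ put $\Lambda(U)=N^{|U|-1}p^{e(U)}\ge1$. If $U$ is tight, then $\Lambda(U)=\lambda^{e(U)}=N^{o(1)}$. Otherwise $\Lambda(U)\ge N^{\Omega(1)}$.

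The function $e(\cdot)$ is supermodular and satisfies $e(U)\le m(|U|-1)$ for nonempty $U$. Hence the union and the intersection of two intersecting tight sets are tight.

Fix a good role $v$. Its *blocks* are $\{v\}$ and the maximal tight subsets of $[r]\setminus\{v\}$. They partition $[r]$. An edge of $P$ is *inner* if it lies inside a block, and *outer* otherwise. Let $i_v$ be the number of inner edges, and put $M_v=N^{r-1}p^{i_v}$. Then
$$NM_v=\prod_{B\text{ a block}}N\Lambda(B).\tag{1}$$
There are at least two blocks, so $M_v\ge N$.

For a nonempty subset $U$ of a block $B$, let $\overline U\subseteq B$ be the smallest tight set containing $U$. For large $N$ we have $\Lambda(U')\ge\Lambda(\overline U)$ whenever $U\subseteq U'\subseteq B$.

Expose a sample $W_0$. A map $\psi:B\to V$ is *present* if its labelled edges lie in $W_0$. Given a constant $K$, a present map $\psi$ is *light* if, for every nonempty $U\subseteq B$, at most $K\Lambda(B)/\Lambda(\overline U)$ present maps $B\to V$ agree with $\psi$ on $U$.

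A *$v$-candidate* is a map $[r]\to V$ whose restriction to every block is light. It need not lie in $\mathcal K$. Whether a map is a $v$-candidate does not depend on its value at $v$.

**Lemma 8.** *Let $0<\delta<1$, $C_0=2^{r(r+1)}$ and $K=4r2^rC_0/\delta$, and let $C$ be large in terms of $\delta$ and $P$. Fix a list of at most $2^{(r+1)N}$ families $\mathcal D\subseteq V^{[r]}$, each of size at least $\delta N^r$. Then whp, for every good $v$:*

*(i) each block $B$ has at most $2^{r+1}N\Lambda(B)$ present maps, so there are at most $C_0NM_v$ $v$-candidates;*

*(ii) each listed family $\mathcal D$ contains at least $|\mathcal D|p^{i_v}/4$ $v$-candidates.*

*Proof.* For a nonempty $U\subseteq B$, let $Y_U$ count the ordered pairs of present maps $B\to V$ that agree on $U$. Summing over the exact set $U'$ of agreement gives
$$\mathbb EY_U\le\sum_{U\subseteq U'\subseteq B}\frac{N\Lambda(B)^2}{\Lambda(U')}\le 2^r\frac{N\Lambda(B)^2}{\Lambda(\overline U)}.$$

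The variance of $Y_U$ is at most a constant times the expected number of sequences of four present maps in which each map after the first agrees somewhere with an earlier one. The first map contributes a factor $N\Lambda(B)$ to this expectation. For a later map, let $U'\ne\emptyset$ be the set of coordinates at which it agrees with some earlier map. There are $O(N^{|B|-|U'|})$ such maps, and each has at least $e(B)-e(U')$ new labelled edges. So it contributes a factor $O(\Lambda(B)/\Lambda(U'))\le N^{o(1)}$.

Thus $\operatorname{Var}Y_U\le N^{1+o(1)}$. By Chebyshev's inequality, whp
$$Y_U\le2^{r+1}N\Lambda(B)^2/\Lambda(\overline U)$$
for all $B$ and $U$. The case $U=B$, together with (1), gives (i).

It also follows that at most $2^r2^{r+1}N\Lambda(B)/K$ present maps on $B$ are not light. Hence at most $r2^rC_0NM_v/K=\delta NM_v/4$ maps are present on every block without being candidates.

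Let $X$ count the members of $\mathcal D$ that are present on every block. Then $\mathbb EX=|\mathcal D|p^{i_v}\ge\delta NM_v$. If $i_v=0$, then $X$ is deterministic. Otherwise the overlap sum in Janson's inequality [8], including diagonal terms, is at most
$$\sum_A N^{2r-|\bigcup A|}p^{2i_v-|A|}\le 2^{e(P)}\frac{(NM_v)^2}{\lambda N}.$$
Here $A$ runs over nonempty sets of inner edges, and we used $|A|\le m(|\bigcup A|-1)$. Therefore
$$\mathbb P(X<\mathbb EX/2)\le\exp\big(-\delta^2\lambda N/2^{e(P)+3}\big).$$
For large $C$ we can take a union bound over the list. Subtracting the non-candidates gives (ii). ∎

## 4. Completing candidates independently

We first prove a general coupling lemma. Each round is Riordan's procedure [15], except that an unsafe test is postponed to a fresh round. This lets us verify the hypothesis with little more than a first moment estimate. Write $J_\pi$ for a $\pi$-random subset of $J$.

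**Lemma 9.** *Let $(E_j)_{j\in J}$ be a finite family of $b$-subsets of a finite set $X$, with repetitions allowed, and let $2\pi\le p^b$. For $I\subseteq J$ put $E_I=\bigcup_{i\in I}E_i$ and*
$$Q_j(I)=\pi\sum_{i:\,E_i\cap E_j\neq\emptyset}p^{-|E_i\cap(E_j\cup E_I)|}.$$
*Suppose that $\mathbb P(Q_j(J_\pi)>1/4)\le\vartheta$ for all $j$. Then, for every $a\in\mathbb N$, one can couple $J_\pi$ with $a$ independent $p$-random subsets of $X$ so that their union contains $E_{J_\pi}$ with probability at least $1-|J|\vartheta^a$.*

*Proof.* We run $a$ rounds, in which indices are accepted or rejected. Each round uses a fresh $p$-random set $W$ and fresh independent bits $z_j$ of mean $2\pi p^{-b}$. Let $\mathcal E_j$ be the event that $E_j\subseteq W$ and $z_j=1$.

Go through the undecided indices in a fixed order. On reaching $j$, let $I$ be the set accepted so far in this round. If $Q_j(I)>1/4$, postpone $j$. Otherwise let $\pi_j$ be the conditional probability of $\mathcal E_j$ given the history. We show below that $\pi_j\ge\pi$. With probability $\pi/\pi_j$, test whether $\mathcal E_j$ holds. Accept $j$ if it is tested and the test succeeds, and reject it otherwise.

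To bound $\pi_j$, let $\mathbb P'$ be the product measure obtained by conditioning on the successful tests of this round. Let $\mathcal N_0$ be the event that none of the previously failed $\mathcal E_i$ with $E_i\cap E_j=\emptyset$ holds. Let $\mathcal N_1$ be the corresponding event for the other failed tests. Both events are decreasing, and $\mathcal N_0$ is independent of $\mathcal E_j$. Harris's inequality and a union bound give
$$\pi_j=\mathbb P'(\mathcal E_j\mid\mathcal N_0\cap\mathcal N_1)\ge\mathbb P'(\mathcal E_j\cap\mathcal N_1\mid\mathcal N_0)\ge\mathbb P'(\mathcal E_j)\,\mathbb P'(\mathcal N_1\mid\mathcal E_j)\ge2\pi\big(1-2Q_j(I)\big)\ge\pi.$$

After the last round, decide any remaining indices by independent $\pi$-coins. Each index is decided once and is accepted with conditional probability exactly $\pi$. So the accepted set has the law of $J_\pi$.

It remains to bound the probability that $j$ is postponed in every round. Within a round, toss an auxiliary $\pi$-coin for each index that is postponed or was decided in an earlier round. Let $I^+$ consist of the indices accepted in this round and those whose auxiliary coin succeeds. Given the earlier rounds, $I^+$ has the law of $J_\pi$. Since $Q_j$ is increasing, $j$ is postponed only if $Q_j(I^+)>1/4$. Hence $j$ is postponed $a$ times with probability at most $\vartheta^a$. A union bound finishes the proof. ∎

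**Lemma 10.** *Fix $W_0$ satisfying Lemma 8(i), a good role $v$, and a constant $K_2\ge1$. Let $J$ be the set of $v$-candidates and let $\pi=K_2\log N/M_v$. If $C$ is large in terms of $K$, $K_2$ and $P$, then $J_\pi$ can be coupled with $O_P(1)$ fresh samples so that whp their union contains all outer labelled edges of all members of $J_\pi$.*

*Proof.* We apply Lemma 9, where $E_\phi$ is the set of outer labelled edges of $\phi$ and $b$ is the number of outer edges. Put $D=K^rK_2\log N$. If $\rho<\infty$, then $D\lambda^{-\rho}$ is a constant that tends to zero as $C$ grows.

We have $\pi p^{-b}=K_2\log N/\Lambda([r])\le1/2$, because either $[r]$ is not tight or $e([r])\ge\sigma_v\ge\rho$. Since $|J|\le N^r$, it suffices to show that
$$\mathbb P(Q_\phi(J_\pi)>1/4)\le N^{-\Omega_P(1)}\quad\text{for every }\phi\in J.\tag{2}$$

*Weights.* For a nonempty set $A$ of outer edges, define
$$U(A)=\bigcup A,\qquad T(A)=\bigcup_{B:\,B\cap U(A)\ne\emptyset}\overline{B\cap U(A)} .$$
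Let $g(A)$ be $|A|$ plus the number of inner edges inside $T(A)$. Then $g(A)\le e(T(A))\le m(|T(A)|-1)$. Call $A$ *critical* if equality holds throughout.

Let $n(A)$ be the largest number of candidates with a common restriction to $U(A)$, and put $w(A)=\pi n(A)p^{-|A|}$. Given such a restriction, a block $B$ meeting $U(A)$ has at most $K\Lambda(B)/\Lambda(B\cap T(A))$ light extensions. Any other block has at most $KN\Lambda(B)$ light maps. By (1),
$$w(A)\le\frac{D}{N^{|T(A)|-1}p^{g(A)}}\le D\lambda^{-g(A)}.\tag{3}$$
By the first inequality, there is $\epsilon_0=\epsilon_0(P)>0$ such that $w(A)\le N^{-2\epsilon_0}$ for every noncritical $A$.

*Critical sets.* If $A$ is critical, then $T(A)$ is tight and $A$ consists of all outer edges inside it. A tight set avoiding $v$ lies in one block and so contains no outer edge. Hence $v\in T(A)$. It follows that $v\in U(A)$ and $g(A)\ge\sigma_v\ge\rho$. In particular, $\rho<\infty$ and $w(A)\le1$.

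If $A$ and $A'$ are disjoint critical sets, then $T(A)\cap T(A')=\{v\}$. Indeed, this intersection is tight. If it had at least two vertices, it would contain an edge through $v$, since otherwise deleting $v$ would violate $e(U)\le m(|U|-1)$. That edge would be outer, so it would lie in both $A$ and $A'$. Consequently, pairwise disjoint critical sets $A_0,\dots,A_\ell$ satisfy
$$g(A_0\cup\dots\cup A_\ell)\ge\sum_i e(T(A_i))\ge(\ell+1)\rho.\tag{4}$$

*Expanding $Q_\phi$.* Let $A_0,\dots,A_\ell$, with $\ell\ge0$, be disjoint nonempty sets of outer edges, and let $A$ be their union. Let $Y(A_0,\dots,A_\ell)$ be $\pi p^{-|A|}$ times the number of tuples $(\phi',\phi_1,\dots,\phi_\ell)$ such that:

- $\phi'\in J$ agrees with $\phi$ on $U(A_0)$;
- $\phi_1,\dots,\phi_\ell$ are distinct members of $J_\pi$;
- $\phi_i$ agrees with $\phi'$ on $U(A_i)$ for each $i\ge1$.

Then $Q_\phi(J_\pi)$ is at most the sum of these $O_P(1)$ variables. To see this, consider the term of $\phi'$ in $Q_\phi(J_\pi)$. Let $A_0$ index $E_{\phi'}\cap E_\phi$. Assign each other element of $E_{\phi'}\cap E_{J_\pi}$ to one member of $J_\pi$ that has this labelled edge, and let $A_1,\dots,A_\ell$ index the resulting groups.

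Suppose some $A_i$ is not critical. Choosing $\phi'$ first and then the $\phi_i$ gives
$$\mathbb EY(A_0,\dots,A_\ell)\le\prod_{i=0}^\ell w(A_i)\le N^{-2\epsilon_0}.$$
So this variable is at most $N^{-\epsilon_0}$ with probability at least $1-N^{-\epsilon_0}$.

Suppose instead that all $A_i$ are critical. Then $\phi_i(v)=\phi'(v)=\phi(v)$ for all $i$. The number of members of $J_\pi$ sending $v$ to $\phi(v)$ is binomial with mean at most $D$. It is therefore at most $2D$ with probability at least $1-e^{-D/3}\ge1-N^{-1/3}$. On this event, choose the $\phi_i$ first. They and $\phi$ determine $\phi'$ on $U(A)$. By (3) and (4),
$$Y(A_0,\dots,A_\ell)\le(2D)^\ell w(A)\le(2D\lambda^{-\rho})^{\ell+1}.$$
This is arbitrarily small for large $C$. Summing over all choices of $A_0,\dots,A_\ell$ proves (2). ∎

## 5. A spread tiling by candidates

For a good role $v$, a *$v$-socket* is a map $\omega:[r]\setminus\{v\}\to V$. An element $x$ *fits* $\omega$ if extending $\omega$ by $v\mapsto x$ gives a member of $\mathcal K$. The pair $(\omega,x)$ is then a *$v$-marked copy*. We call a $v$-socket, and any marked copy using it, a *candidate* if its extensions are $v$-candidates.

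**Lemma 11.** *There are $\delta$ and $K_1$, depending only on $P,\beta,\gamma,L$, with the following property. Take $K$ as in Lemma 8 and $C$ large. Then whp $W_0$ admits a random tiling $\mathcal A$ of $V$ by marked candidates such that*
$$\mathbb P(z_1,\dots,z_u\in\mathcal A)\le\prod_{i=1}^u\frac{K_1}{M_{v(z_i)}}$$
*for all distinct marked copies $z_1,\dots,z_u$. Here $v(z)$ is the marked role of $z$.*

*Proof.* Put $L_0=L(1/8)$. Choose constants from right to left with
$$\delta\ll\zeta\ll\eta\ll\xi\ll\mu\ll\nu\ll\kappa\ll\epsilon\ll\beta,\gamma,1/L_0,1/r,$$
and also $\zeta\ll1/L(\eta)$. We begin with two deterministic preparations.

**Classes.** By (R), for every nonempty $X\subseteq V$ there is a good role $v$ such that the fitting relation between $X$ and the $v$-sockets has density at least $\beta/r$. Apply Lemma 6 repeatedly to the unclassified elements, as long as at least $\epsilon N$ remain. We obtain a partition $V=V_0\cup V_1\cup\dots\cup V_q$ and, for each $j\ge1$, a good role $v_j$ and a family $\Omega_j$ of $v_j$-sockets, with the following properties.

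- We have $|V_0|\le\epsilon N$. For $j\ge1$ we have $|V_j|\ge\kappa N$ and $|\Omega_j|\ge\kappa N^{r-1}$.
- Every pair $(x,\omega)\in V_j\times\Omega_j$ has at least $\kappa N^r$ *switchers*. A switcher is a $v_j$-marked copy $(\omega',y)$ such that $x$ fits $\omega'$ and $y$ fits $\omega$.

In particular $q\le1/\kappa$, and each class $V_j$ with $j\ge1$ lies in the sort of $v_j$.

**Indices.** The *index* of a set $S\subseteq V\setminus V_0$ is $(|S\cap V_j|)_{j=1}^q$. Call a vector $\tau$ *frequent* if at least $\nu N^r$ copies avoid $V_0$ and have index $\tau$. There are at most $q^r$ frequent vectors. We claim:

> (∗) The index of every balanced $r$-set $S\subseteq V\setminus V_0$ is a sum of $L_0+1$ frequent vectors minus a sum of $L_0$ frequent vectors.

Choose $S'$ uniformly among the sets with the same index as $S$. It is balanced. Then choose a uniform balanced $rL_0$-set $U\subseteq V\setminus S'$. By (T), both $U$ and $U\cup S'$ have tilings with probability at least $3/4$. The probability that $U$ meets $V_0$ is at most $2rL_0\epsilon<1/4$.

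At most $q^r\nu N^r$ copies avoid $V_0$ and have an index that is not frequent. Each lies in $U\cup S'$ with probability $O_{r,\kappa,L_0}(N^{-r})$. So the probability that any of them does is less than $1/4$. Hence some outcome gives tilings of $U\cup S'$ and $U$ using only frequent indices. Their difference proves (∗).

Put $h=\lceil\xi N\rceil$ and
$$(a_1,\dots,a_q)=h\sum_{\tau\text{ frequent}}\tau .$$
Each class meets some balanced $r$-set avoiding $V_0$. So (∗) implies $a_j\ge h$ for all $j$. Also $\sum_ja_j\le rq^rh$.

**Draws.** To *draw* from a family of $v$-marked copies or $v$-sockets means to choose a member uniformly among those that are candidates and avoid all elements used so far. In every draw below, the members avoiding the used elements will have density at least $\delta$ among all maps with the relevant domain.

Identify a family of sockets with the family of all their extensions. Apply Lemma 8 to all families of size at least $\delta N^r$ obtained by intersecting a box with one of the following:

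- $\mathcal K$, or the copies of a given index;
- the switchers of a given pair;
- some $\Omega_j$, or the $v$-sockets that a given element fits.

This list has at most $N^{O(1)}2^{rN}$ members and does not depend on $W_0$. Fix $W_0$ satisfying Lemma 8. Every draw is then uniform on at least $\delta NM_v/4$ marked copies, or on at least $\delta M_v/4$ sockets.

Fix one good role $v_0$. The tiling is built in seven steps. Steps 1–3 use at most $2r^2\mu N$ elements, so the density requirement holds in these steps because $\mu\ll\nu,\kappa,\beta$.

**Step 1: switchers.** For each good $v$, draw $\lceil\mu N\rceil$ $v$-marked copies from $\mathcal K$.

Fix $(x,\omega)\in V_j\times\Omega_j$. Throughout this step, at least $\kappa N^r/2$ of its switchers avoid the used elements. By Lemma 8, each draw with role $v_j$ gives a switcher for this pair with conditional probability at least $\kappa/(8C_0)$. By Chernoff's inequality and a union bound, with probability at least $1/2$ every pair receives at least $\kappa\mu N/(16C_0)$ switchers. We condition on this event.

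**Step 2: stock.** For each frequent $\tau$, draw $2h$ copies of index $\tau$, marked at $v_0$.

**Step 3: empty sockets.** For each $j$, draw $a_j$ sockets from $\Omega_j$. Their union is balanced. Indeed, adding $a_j$ further elements of each $V_j$ would give a balanced set, and $(a_j)_j$ is itself a sum of indices of balanced sets.

**Step 4: exceptional elements.** For each $x\in V_0$ in turn that is still unused, draw a socket that $x$ fits, using the role given by (R), and put $x$ in it. At most $2r\epsilon N$ elements are used in Steps 1–4. So at least $\beta N^{r-1}/2$ of the sockets for $x$ always avoid the used elements.

**Step 5: an almost perfect tiling.** The used set is now balanced and has size at most $\gamma N$. Let $X$ be its complement. Write $|X|=rn'$ and $L_1=L(\eta)$.

Fix a tiling of each balanced $rL_1$-subset of $X$ that has one. Let $U$ be a uniform balanced $rL_1$-subset of $X$, and put
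$$f(\phi)=\frac{n'}{L_1}\,\mathbb P(\phi\text{ belongs to the fixed tiling of }U).$$
The total weight at each element is at most $1$, and each copy has weight at most $(L_1/n')^{r-1}$. By (T), the total weight is at least $(1-\eta)n'$.

Apply Lemma 7 to the copies inside $X$. The weight outside dense cells is at most $\eta n'$. From each dense cell $\Gamma$, draw $\lfloor(1-\eta)f(\Gamma)\rfloor$ copies, marked at $v_0$. These draws use at most a $(1-\eta)$-fraction of each part. Since $\eta\ge\zeta$, each dense cell always has at least $\zeta(\zeta^2|X|/q_0)^r\ge\delta N^r$ copies avoiding the used elements.

At least $(1-\eta)(1-2\eta)n'-q_0^r\ge(1-3\eta)n'$ copies are drawn. The set $X'$ of unused elements is balanced, avoids $V_0$, and has size at most $3\eta N$.

**Step 6: correcting the index.** Split $X'$ into balanced $r$-sets and apply (∗). This writes the index of $X'$ as $\sum_\tau b_\tau\tau$, where $\tau$ runs over frequent vectors and the integers $b_\tau$ satisfy $|b_\tau|\le(2L_0+1)3\eta N\le h$.

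For each $\tau$, delete $h-b_\tau$ of the stock copies of index $\tau$. Exactly $a_j$ elements of each $V_j$ are now uncovered.

**Step 7: switching.** For each $j$, pair the uncovered elements of $V_j$ with the empty sockets drawn from $\Omega_j$ by a uniformly random bijection.

For each pair $(x,\omega)$ in turn, choose uniformly one of its switchers $(\omega',y)$ from Step 1 that has not yet been chosen. Replace this switcher by $(\omega',x)$ and $(\omega,y)$. Since $\xi\ll\mu,\kappa$, there are always at least $\kappa\mu N/(32C_0)$ choices. The new marked copies are candidates because their sockets are. This completes the tiling $\mathcal A$.

**Spread.** All implicit constants below are independent of $C$.

First condition on Steps 1–6, and consider the event that $u'$ specified disjoint marked copies are created in Step 7. Each of them determines the switcher it must come from, through either its socket or its marked element. It also determines one member of the pair to which that switcher must be assigned.

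Suppose that $b$ switchers are specified twice, so that $u'-b$ distinct switchers are specified. Then $b$ pairs of the random bijections are prescribed. This has probability at most $(3/h)^b$, since $(a-i)!/a!\le(3/a)^i$ for $0\le i\le a$. Given the bijections, $u'-b$ choices of switchers are prescribed, each with conditional probability $O(1/N)$. So the event has probability at most $(O(1)/N)^{u'}$.

Now number the draws in advance, reserving one possibly skipped draw for each element of $V_0$. There are at most $2N$ draws. Ignore the conditioning in Step 1 for the moment. A given draw produces a given $v$-socket, alone or within a marked copy, with conditional probability at most $4/(\delta M_v)$. A given draw in Step 1, 2 or 5 produces a given $v$-marked copy with conditional probability at most $4/(\delta NM_v)$.

We may assume that $z_1,\dots,z_u$ are disjoint, so their sockets come from distinct draws. Each $z_i\in\mathcal A$, with marked role $v$, has one of three origins.

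1. It was drawn in Step 1, 2 or 5. Summing over the draw gives a factor at most $8/(\delta M_v)$.
2. It was formed in Step 4. Its marked element determines the draw, giving a factor at most $4/(\delta M_v)$.
3. It was created in Step 7. Drawing its socket gives a factor at most $8N/(\delta M_v)$, and Step 7 gives a further factor $O(1/N)$.

These factors multiply, because all the bounds hold conditionally on the past. Sum over the $3^u$ choices of origins, and multiply by $2$ for the conditioning in Step 1. This gives the required bound for a suitable $K_1$. ∎

**Proof of Theorem 4.** Take $\delta,K,K_1$ from Lemma 11, put $K_2=\max\{1,K_0K_1\}$, and then choose $C$ large. Whp $W_0$ satisfies Lemma 8(i) and Lemma 11. Fix such a $W_0$.

Independently for each good $v$, keep each $v$-candidate with probability $K_2\log N/M_v$. By Lemma 5, whp the kept candidates contain a tiling of $V$ by marked copies. The inner labelled edges of these copies lie in $W_0$. Apply Lemma 10 with separate samples for each $v$. Then whp their outer labelled edges lie in the union of $O_P(1)$ further independent samples. By the observation at the start of Section 3, this proves the theorem. ∎

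## 6. The lower bound

The obstructions are those identified in [9]. We include a proof that covers all three models.

**Lemma 12.** *In the setting of Section 2, suppose that all roles $v$ of some sort $R_i$ satisfy $\sigma_v\le\rho$. If $c>0$ is small and $G$ has edge probability $p\le cN^{-1/m}(\log N)^{1/\rho}$, then whp $V$ has no tiling by copies that map all edges of $P$ into $G$.*

*Proof.* By monotonicity we may take $p=\lambda N^{-1/m}$ with $\lambda=c(\log N)^{1/\rho}$. A *piece* is a hypergraph with vertices in $V$ that is isomorphic to $P[U]$ for some tight $U$ with $|U|\ge2$. Two pieces with $u\ge1$ common vertices have at most $m(u-1)$ common edges. So the expected number of ordered pairs of pieces in $G$ with a common edge is at most $N^{1+o(1)}$.

Suppose $\rho=\infty$. The number of pieces in $G$ has mean $O(cN)$ and variance at most $N^{1+o(1)}$. For small $c$ it is whp less than $n$, whereas a tiling requires at least $n$ pieces.

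Suppose $\rho<\infty$. For $x\in V^i$, let $\mathcal B_x$ be the event that $x$ lies in a piece of $G$ with at most $\rho$ edges. A tiling requires every $\mathcal B_x$ to hold. By Harris's inequality, $\mathcal B_x$ fails with probability at least $\exp(-O(\lambda^\rho))\ge N^{-1/4}$.

By the van den Berg–Kesten inequality, the covariance of the indicators of $\mathcal B_x$ and $\mathcal B_y$ is at most the probability that $G$ has pieces through $x$ and $y$ with a common edge. Thus the number of failures has mean $\Omega(N^{3/4})$ and variance at most $N^{1+o(1)}$. It is positive whp. ∎

## 7. Proofs of Theorems 1 and 2

For Theorem 1, take $P=F$, a single sort, $\rho=\sigma$, and all injections as copies. Conditions (R) and (T) are immediate, so Theorem 4 and Lemma 12 apply. We turn to Theorem 2.

### Encoding the models

In model U, let $P=F$ and let $\mathcal K$ consist of the embeddings of $F$ in $H$.

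In models C and I, the roles are the $s$ vertices of $F$ and one colour role for each of its $t$ edges. The two sorts of $V$ are the $sn$ vertices and the $tn$ colours. A copy is a sort-preserving injection under which every edge of $F$ lies in the host of its assigned colour.

In model C, let $P$ be $F$ with the colour roles isolated. The value of $m$ and the values $\sigma_v$ of the vertex roles are unchanged. Colour roles have value $\infty$.

In model I, let $P$ be the expansion of $F$ used in [6], in which each edge is enlarged by its own colour role. The edges of the random $(k+1)$-graph that contain exactly one colour encode the independent sparsifications.

Consider a set of $u\ge1$ vertex roles and $a$ colour roles that spans $b$ edges of this expansion. Then $b\le a$ and $b\le m(u-1)$, so
$$u+a-1\ge(1+1/m)b.$$
Equality holds exactly when the vertex roles form a tight set of $F$ and the colour roles are those of its edges. Hence $1/m_1(P)=1+1/m$, vertex roles keep their values $\sigma_v$, and the colour role of $e$ has value $\sigma_e$.

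Lemma 12 now proves (a), with $\rho=\sigma$ in models U and C and $\rho=\sigma^*$ in model I. For the other parts we verify (T) and (R). In model U, colours are simply omitted from the arguments.

### Condition (T)

Take $\gamma\ll\alpha,1/r,1/k$, and let $L=L(\eta)$ be large. Sample the elements of $U$ independently from their sorts in $V\setminus Z$. For fixed $L$, this changes probabilities by $o(1)$.

Fix $d$ vertex positions and one colour position in $U\cup S$, and condition on their values. Consider the proportion of $(k-d)$-sets of other vertex positions of $U$ that complete the $d$ vertices to an edge of that colour. Its mean is at least $\delta_0+3\alpha/4$, and changing one position changes it by $O(1/L)$. By McDiarmid's inequality, it is at least $\delta_0+2\alpha/3$ except with probability $e^{-\Omega(L)}$.

There are $O(L^{d+1})$ choices of positions. So with probability at least $1-\eta$, the system induced on $U\cup S$ has relative degree at least $\delta_0+\alpha/2$. It then has a tiling by the definition of $\delta_0$.

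### Condition (R) for part (c)

Given $x$, apply (T) with $\eta=1/8$ and with $S=Z$ a uniform balanced $r$-set containing $x$. With probability at least $7/8$, the set $U\cup S$ contains a copy through $x$. Any given copy through $x$ lies in $U\cup S$ with probability $O(N^{1-r})$. So $x$ lies in $\Omega(N^{r-1})$ copies. Every role is good for $\rho=\sigma_-$, so (R) follows.

### Condition (R) for part (d)

Send any role of the correct sort to $x$, and map the other roles independently and uniformly to their sorts. The relative minimum vertex degree and the edge density of a host are at least its relative minimum $d$-degree. So each of the $t$ edges fails to lie in its host with probability at most $1/t-\alpha+o(1)$. The map is therefore a copy with probability at least $t\alpha-o(1)$. This proves (R) with $\rho=\sigma$ in models U and C, and with $\rho=\sigma^*$ in model I.

### Condition (R) for part (b)

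Let $k=2$ and $\chi=\chi(F)$. Turán graphs show that $\delta_0\ge1-1/(\chi-1)$.

In models C and I, let $H$ consist of the pairs that lie in at least $\alpha tn/2$ hosts. By double counting, $H$ has relative degree at least $\delta_0+\alpha/2$. Each edge of $H$ can be given $\Omega(n)$ colours. In all three models, any set of at most $\chi-1$ vertices has $\Omega(n)$ common neighbours in $H$.

We use supersaturation in its standard form: a set of $\Omega(n^\chi)$ ordered $\chi$-tuples of vertices contains $\Omega(n^{s\chi})$ products of $\chi$ disjoint $s$-sets.

*Vertices.* Fix a vertex $x$ and any $v\in V(F)$. Greedily we find $\Omega(n^\chi)$ cliques $(z_1,\dots,z_\chi)$ of $H$ in which $z_2,\dots,z_\chi$ are adjacent to $x$, choosing $z_1$ last. Properly colour $F$ with $v$ in the first class. Supersaturation gives $\Omega(n^{s-1})$ embeddings of $F$ in $H$ with $v\mapsto x$.

So every vertex takes every vertex role in $\Omega(N^{r-1})$ copies. This settles model U. It also settles model C, where all colour roles are good and the argument for (c) applies to the colours.

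*Colours in model I.* It remains to show that each colour $i$ takes a role $e$ with maximal $\sigma_e$ in $\Omega(N^{r-1})$ copies. It suffices to find $\Omega(n^s)$ injections of $V(F)$ that map $e$ into $H_i$ and all other edges into $H$.

Suppose first that $F$ has a bridge $e=ab$. If $m=1$, then every edge has value $1$. If $m>1$, then any $U\supseteq e$ satisfies
$$e(U)\le m(|U|-2)+1<m(|U|-1),$$
so $\sigma_e=\infty$. In both cases $\sigma_e$ is maximal.

For each edge $xy$ of $H_i$, embed the component of $F-e$ containing $a$ into $H$ with $a\mapsto x$. Embed the rest of $F-e$ into $H$ with $b\mapsto y$. The argument for vertices gives $\Omega(n^{s-2})$ choices, of which only $O(n^{s-3})$ are not injective. Summing over $xy$ gives the required count.

Suppose next that $F$ has no bridge. Then $\delta^T_{F,1}\ge1/2$, as observed in [14]: take one host to be a balanced complete bipartite graph and all others to be its complement. Hence $H\cap H_i$ has $\Omega(n^2)$ edges. These extend greedily to $\Omega(n^\chi)$ cliques $(z_1,\dots,z_\chi)$ of $H$ with $z_1z_2\in H_i$. Given any edge $e$, properly colour $F$ so that $e$ joins the first two classes. Supersaturation gives the required injections.

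Theorem 4 now gives (b), (c) and (d). ∎

## 8. Proof of Proposition 3

Let $J$ be the disjoint union of a 4-cycle and a path on seven vertices. Let $F$ have the edges $\{z\}\cup e$ for $e\in E(J)$, where $z$ is a new vertex called the apex. Then $m=1$, and the only tight set of size at least two consists of $z$ and the 4-cycle. So $\sigma_-=4$ and $\sigma=\infty$.

The hypergraph $F$ is a spanning subgraph of the complete tripartite 3-graph $K_{1,5,6}$. The main theorem of Han, Zang and Zhao [7] gives $\delta_{K_{1,5,6},1}=1/4$. Hence $\delta_{F,1}\le1/4$.

The host is a variant of their covering barrier. Partition $N=12n$ vertices into $X,V_1,V_2,V_3$, with $|X|=\lfloor N^{1/4}\rfloor$ and $|V_1|=|V_2|=\lfloor0.4N\rfloor$. Take all triples inside $V_1\cup V_3$, all triples inside $V_2\cup V_3$, and all triples with one vertex in each of $X,V_1,V_2$. The relative degree is $0.32-o(1)$. By monotonicity, it suffices to treat $p=cN^{-1}(\log N)^{1/4}$.

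Suppose that an embedding of $F$ sends some $u\in V(J)$ into $X$. If $uu'u''$ is a path in $J$, then one of $z,u'$ is sent to $V_1$ and the other to $V_2$. So $u''$ is also sent into $X$. The image therefore contains the cone over a 4-cycle with two vertices in $X$, or the cone over a five-vertex path with three vertices in $X$. The expected number of these configurations after sparsification is $O(|X|^3N^3p^4)=o(1)$.

Thus whp, in any $F$-factor, every vertex of $X$ is an apex and so has a 4-cycle in its link. The sparsified links of the vertices of $X$ are independent. By Harris's inequality, each has no 4-cycle with probability at least $(1-p^4)^{N^4}\ge N^{-1/8}$, provided $c$ is small. Hence whp some link has no 4-cycle, and there is no $F$-factor. ∎
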